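\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amsthm,stmaryrd,enumerate,a4wide}

\newtheorem{open}{Open question}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllr}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\newcommand{\seg}[2]{\llbracket #1, #2 \rrbracket}
\newcommand{\carre}[2]{#1^{#2 \times #2}}
\newcommand{\pbfree}[1]{\textsc{Free}$\big[ #1 \big]$}
\newcommand{\pbkfree}[2]{\textsc{Free}$(#1)\big[ #2 \big]$}
\newcommand{\ttx}{\mathtt{x}}
\newcommand{\tty}{\mathtt{y}}
\newcommand{\ttb}{\mathtt{b}}
\newcommand{\ttc}{\mathtt{c}}
\newcommand{\tth}{\mathtt{h}}
\newcommand{\tto}{\mathtt{o}}
\newcommand{\ttr}{\mathtt{r}}
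\newcommand{\cala}{\mathcal{A}}
\newcommand{\calm}{\mathcal{M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{On the undecidability of freeness for two-by-two matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite set of matrices is a code if distinct sequences of its elements always have distinct products.
Recognizing the codes among sets of three-by-three matrices over the naturals has been known to be undecidable since 1991,
and Cassaigne and Nicolas showed that thirteen matrices suffice.
The two-by-two case has remained open.

We prove that the problem is undecidable
$(i)$ for ten non-singular two-by-two matrices with positive integer entries, and consequently
$(ii)$ for two matrices of dimension $18$, instead of $36$.
Dimension two is optimal.
The case of two to nine two-by-two matrices is left open.
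\end{abstract}

\sloppy

\section{Introduction} \label{sec:intro}

We begin with the notation and the history of the problem.
Our results are stated in Section~\ref{sec:contrib}.

For $m$, $n \in \Z$, we write $\seg{m}{n}$ for the set of integers between $m$ and $n$ inclusive.
For a prime $p$, $\ord_p$ is the $p$-adic valuation on $\Q$.
We repeatedly use the following fact:
if the least valuation among the terms of a sum is finite and attained only once, then it is the valuation of the sum.
A non-singular real matrix
$\left[ \begin{smallmatrix} a & b \\ c & d \end{smallmatrix} \right]$
acts on the projective line $\R \cup \{ \infty \}$ by $u \mapsto (au + b)/(cu + d)$.
Its adjugate, denoted with $\adj$, acts as the inverse map.

\subsection{Freeness problems}

\begin{dfntn}[Code, freeness problem]
A subset $X$ of a semigroup $S$ is a \emph{code} if any two distinct non-empty finite sequences of elements of $X$ have distinct products.
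Following \cite{CN12}, \pbfree{S} is the problem of deciding whether a given finite subset of $S$ is a code,
and \pbkfree{k}{S} is its restriction to subsets with exactly $k$ elements.
\end{dfntn}

\paragraph{Dimension three and above.}
The undecidability of \pbfree{\carre{\N}{3}} is due to Klarner, Birget, and Satterfield \cite{KBS91} (see also \cite{BT21}).
The number of generators was lowered in \cite{CHK99,HHH07}.
Cassaigne and Nicolas \cite{CN12} then proved that \pbkfree{k}{\carre{\N}{3}} is undecidable for all $k \ge 13$,
and that \pbkfree{2}{\carre{\N}{36}} is undecidable.
These results come from the Post correspondence problem,
which is now known to be undecidable for five pairs of words \cite{Neary15} and even for four \cite{HS26}.
Inserting the latter bound into the reductions of \cite[Section~7]{CN12} replaces $13$ with $11$, still in dimension three.

\paragraph{Dimension two.}
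That method cannot reach dimension two,
because the direct product of two free monoids of rank two does not embed into the complex two-by-two matrices \cite{CHK99}.
The decidability of \pbfree{\carre{\N}{2}} is a long-standing question \cite{KBS91,CHK99,BCK04,CN12}.
Algorithms are known for $\mathrm{GL}(2, \Z)$ \cite{CN12},
and for upper-triangular matrices when products are restricted to certain bounded languages \cite{CH14}.
Undecidability was known with other kinds of entries,
namely rational quaternions \cite{BP08} and the elements of a suitable commutative semiring \cite{Honkala14}.

\subsection{Contribution} \label{sec:contrib}

\begin{thrm} \label{th:main}
For every integer $k \ge 10$, \pbkfree{k}{\carre{\N}{2}} is undecidable.
This remains true when the input matrices are required to be non-singular and to have positive entries.
\end{thrm}

The dimension is optimal because multiplication is commutative in dimension one.
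We do not know whether the number $10$ is optimal.
In particular, the decidability of \pbkfree{2}{\carre{\N}{2}} is not settled here.
The rest of the paper is organized as follows.

\paragraph{Section~\ref{sec:automata}.}
We introduce automata that walk in $\Z^2$ and deposit integer marks.
We turn each such automaton into a set of positive two-by-two matrices, one per transition,
which is a code iff no two paths of the automaton have the same effect.

\paragraph{Section~\ref{sec:counter}.}
We simulate an arbitrary two-counter machine with three rational multipliers and one periodic set of integers.

\paragraph{Section~\ref{sec:two-two}.}
We simulate those multipliers with an automaton that has ten transitions, and we prove Theorem~\ref{th:main}.

\paragraph{Section~\ref{sec:higher}.}
We deduce the undecidability of
\pbkfree{6}{\carre{\N}{4}},
\pbkfree{4}{\carre{\N}{6}},
\pbkfree{3}{\carre{\N}{10}}, and
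\pbkfree{2}{\carre{\N}{18}}.

\subsection{Related work}

The closest result is the recent theorem of Quartz, Shevchenko, De~Sterck, and Liu \cite{QSDL26}:
mortality is undecidable for sets of $5799$ two-by-two integer matrices.
They too simulate a counter machine on the projective line,
and they too rely on $p$-adic valuations and on a change of coordinates for each state.
Their theorem does not decide the status of freeness.
Their sets contain a singular matrix, and are therefore never codes \cite{CHK99}.
Moreover, their reduction analyzes the products that map one given point to another,
whereas we must rule out a coincidence between any two products.
Yang and Zhang \cite{YZ26} recently proved that free generation of a \emph{group} by two integer matrices is undecidable in some large dimension.

Several of our tools are borrowed.
Storing counters as exponents of primes goes back to Minsky \cite{Minsky67} and Conway \cite{Conway72}.
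Walks that leave marks are products in a wreath product;
they are used in the undecidability proofs of Lohrey, Steinberg, and Zetzsche \cite{LSZ15}.
Slanted lines that join two axes encode arithmetic maps in work of Kazachkov \cite{Kazachkov26} (see also \cite[Section~3.2]{YZ26}).
Section~\ref{sec:ping-pong} is a ping-pong argument over real and $p$-adic fields, in the tradition of Tits \cite{Tits72}.

\section{Marking automata} \label{sec:automata}

\subsection{Definitions}

Let $R \defeq \Z[\ttx^{\pm 1}, \tty^{\pm 1}]$.
For each $\gamma = (x, y) \in \Z^2$, put
$$
[\gamma] \defeq \ttx^x \tty^y \qquad \text{and} \qquad \lambda(\gamma) \defeq x + 2y \, .
$$
The \emph{support} of an element of $R$ is the set of those $\gamma$ for which the coefficient of $[\gamma]$ is non-zero.

\begin{dfntn}[Marking automaton] \label{def:automaton}
A \emph{marking automaton} has a set of states $\seg{1}{q}$ and finitely many transitions.
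Each transition $e$ has a source state, a target state, a \emph{move} $d(e) \in \Z^2$, and a \emph{stamp} $P(e) \in R$.
Two conditions are required:
\begin{enumerate}[$(i)$.]
\item if the target of $e$ is $1$, then its source is $1$ and $\lambda(d(e)) < 0$;
\item if the target of $e$ is not $1$, then $\lambda(d(e)) > 0$.
\end{enumerate}
A transition from state $1$ to another state is called a \emph{bridge}.
\end{dfntn}

A \emph{path} is a non-empty word $\pi = e_1 e_2 \dotsm e_k$ of transitions in which the target of each letter is the source of the next.
Put $\gamma_j \defeq d(e_1) + \dotsb + d(e_j)$ for $j \in \seg{0}{k}$.
We say that $e_j$ is \emph{taken at} $\gamma_{j-1}$, and we put
$$
d(\pi) \defeq \gamma_k
\qquad \text{and} \qquad
P(\pi) \defeq \sum_{j = 1}^k [\gamma_{j-1}] P(e_j) \, .
$$
A path contains at most one bridge.
If there is one, then the point $\gamma$ at which it is taken is the \emph{pivot} of $\pi$, and we put $G(\pi) \defeq [\gamma]$.
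Otherwise, we put $G(\pi) \defeq 0$.

\begin{dfntn}[Ambiguity]
Two paths are \emph{equivalent} if they have the same source, the same target, and the same images under $d$, $P$, and $G$.
A marking automaton is \emph{ambiguous} if it has two distinct equivalent paths.
\end{dfntn}

The remainder of the section is devoted to the proof of:

\begin{thrm} \label{th:transfer}
Given a marking automaton whose transitions are pairwise inequivalent,
one can compute, for each transition $e$, a non-singular matrix $M_e \in \carre{\N}{2}$ with positive entries.
These matrices are pairwise distinct, and they form a code iff the automaton is not ambiguous.
\end{thrm}

Fix such an automaton.
After adding a state, we may assume that $q \ge 2$ and that state $q$ is neither the source nor the target of a transition.

\subsection{From paths to affine maps}

Let $\Sigma$ be the union of the supports of the stamps, let $\kappa$ be its cardinality,
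and let $A$ bound the absolute values of the coefficients of the stamps.
Fix an integer $n > \binom{4\kappa + 4}{2}$.
For $i \in \seg{1}{n}$, put $\ell_i(x, y) \defeq \lambda_0 \lambda(x, y) + i x$,
where the positive integer $\lambda_0$ is so large that each $\ell_i$ has the same sign as $\lambda$ on each move.
The linear forms $\ell_i$ are pairwise non-proportional.

Choose distinct primes $p_1$, \ldots, $p_n$ greater than $\max \{ 4 \kappa A, q \}$, and put
$$
Q \defeq p_1 p_2 \dotsm p_n \,, \qquad v_i \defeq \ord_{p_i} \,, \qquad E \defeq q + 2 \, .
$$
Let $\chi \colon R \to \Z[1/Q]$ be the ring homomorphism given by
$$
\chi([\gamma]) \defeq \prod_{i = 1}^n p_i^{-E \ell_i(\gamma)} \, .
$$
We abbreviate $\chi([\gamma])$ to $\chi(\gamma)$.
Although $\chi$ is not injective, it separates the polynomials that come from paths:

\begin{lmm} \label{lem:separate}
For any two paths $\pi$ and $\pi'$, there exists $i \in \seg{1}{n}$ with the following properties.
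\begin{enumerate}[$(i)$.]
\item If $d(\pi) \ne d(\pi')$ then $\ell_i(d(\pi)) \ne \ell_i(d(\pi'))$.
\item Let $F$ be either $P(\pi) - P(\pi')$ or $G(\pi) - G(\pi')$.
If $F \ne 0$ then $\chi(F) \ne 0$ and $E$ divides $v_i(\chi(F))$.
\end{enumerate}
\end{lmm}

\begin{proof}
Call a finite subset of $\Z^2$ a \emph{chain} if all the forms $\ell_i$ are injective on it and order it in the same way.
The points at which a path takes its transitions with target $1$ form a chain,
and so do the points at which it takes its other transitions.
Translate these chains by the elements of $\Sigma$.
We find that the support of $P(\pi) - P(\pi')$ is a union of at most $4\kappa$ chains,
and that its coefficients have absolute value at most $4 \kappa A$.

Let $\Gamma$ consist of the greatest element of each of those chains, the points $d(\pi)$ and $d(\pi')$, and the pivots of $\pi$ and $\pi'$, if any.
Then, $\Gamma$ has at most $4 \kappa + 4$ elements.
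At most one of the forms takes equal values at two given distinct points, so some $\ell_i$ is injective on $\Gamma$.
This gives part~$(i)$.
If $F$ is as in part~$(ii)$ and non-zero, then $\ell_i$ attains its maximum on the support of $F$ at a single point $\gamma$.
The coefficient of $[\gamma]$ in $F$ is not divisible by $p_i$.
Hence, $v_i(\chi(F)) = - E \ell_i(\gamma)$.
\end{proof}

Choose positive integers $\alpha$, $\rho$, and $\alpha'$, in that order, such that:
\begin{itemize}
\item $\alpha \equiv 0 \pmod{E}$ and $v_i(Q^\alpha \chi(\delta)) > q$ for all $\delta \in \Sigma$ and all $i$;
\item $\rho \ge 2 \left| Q^\alpha \chi(P(e)) \right| + 6$ for every transition $e$;
\item $\alpha' \equiv q + 1 \pmod{E}$ and $Q^{\alpha'} \ge 2 \rho$.
\end{itemize}
For each path $\pi$, define an affine map $f_\pi$ by
\begin{equation} \label{eq:affine}
f_\pi(u) \defeq \chi(d(\pi)) \, u + Q^\alpha \chi(P(\pi)) + Q^{\alpha'} \chi(G(\pi)) \, .
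\end{equation}
If $\pi = e_1 \dotsm e_k$ then $f_\pi = f_{e_1} \circ \dotsb \circ f_{e_k}$.
Equivalent paths yield the same map.

Define closed arcs $J_s \subseteq I_s$ of the projective line by
\begin{align*}
I_1 & \defeq \{ u : |u| \ge \rho \} \cup \{ \infty \} \,, &
J_1 & \defeq \{ u : |u| \ge \rho + 2 \} \cup \{ \infty \} \,, \\
I_s & \defeq [-\rho, \rho] \,, &
J_s & \defeq [-\rho + 2, \rho - 2] \qquad (s \ge 2) \, .
\end{align*}

\begin{lmm} \label{lem:arcs}
If $\pi$ is a path from $s$ to $t$ then $f_\pi(I_t) \subseteq J_s$.
\end{lmm}

\begin{proof}
It suffices to treat a single transition $e$.
Let $u \in I_t$.
If $t = 1$ then $\chi(d(e)) \ge 2$, so $|f_e(u)| \ge 2\rho - \rho/2 \ge \rho + 2$.
If $t \ne 1$ then $0 < \chi(d(e)) \le 1/2$,
so the sum of the first two terms in Equation~\eqref{eq:affine} has absolute value at most $\rho - 2$.
The third term is zero when $s \ne 1$, and at least $2 \rho$ when $s = 1$.
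\end{proof}

\subsection{Removing the states} \label{sec:ping-pong}

Matrices can be multiplied in any order, and not only along paths.
We give each state its own coordinate on the projective line,
so that a mismatch between two consecutive transitions can be detected.

\begin{lmm} \label{lem:conj}
One can compute integers $B \ge 1$ and $L > q$ with $Q^L > 2B$,
and non-singular matrices $Y_1$, \ldots, $Y_q \in \carre{\Z}{2}$,
such that the following hold for all distinct states $s$ and $t$.
\begin{enumerate}[$(i)$.]
\item $Y_s(J_s)$ and $Y_t(J_t)$ are disjoint subsets of $(0, \infty)$.
\item $Y_s^{-1}([0, \infty])$ lies in the interior of $I_s$.
\item $Y_t^{-1} Y_s(J_s) \subseteq (-B, B)$.
\item For all $u \in \Q$ and all $i$,
if $v_i(u - Q^s) \le q$ then $v_i \left( Y_t^{-1} Y_s(u) - Q^t \right) \ge L$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $Z_1$, \ldots, $Z_q$ be integer matrices acting as
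$$
Z_1(u) = \mu_1 \frac{u - \rho - 1}{u + \rho + 1}
\qquad \text{and} \qquad
Z_s(u) = \mu_s \frac{\rho - 1 + u}{\rho - 1 - u} \quad (s \ge 2) \, ,
$$
where the $\mu_s$ are positive integers.
They satisfy~$(ii)$, and each $Z_s(J_s)$ is a compact subset of $(0, \infty)$.
Choose the $\mu_s$ so that $(i)$ holds.
For $s \ne t$, the compact set $Z_t^{-1} Z_s(J_s)$ does not contain $\infty$:
this follows from~$(ii)$ if $t \ge 2$, and from~$(i)$ if $t = 1$, because $\infty \in J_1$.
Hence, $(iii)$ holds for some $B$.
Choose $L$ accordingly and put
$$
Y_s \defeq
\begin{bmatrix} s \\ 1 \end{bmatrix}
\begin{bmatrix} 1 & -Q^s \end{bmatrix}
+ \nu Q^{L + q} Z_s \, .
$$
Non-singularity and properties $(i)$--$(iii)$ are open conditions, invariant under scaling the matrices.
They therefore hold for every large enough integer $\nu$.
They are also decidable, so a suitable $\nu$ can be found by inspection.

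To check~$(iv)$, write $u = u_1 / u_2$ in lowest terms and put $w \defeq u_1 - Q^s u_2$.
Then, $v_i(w) \le q$: this is the hypothesis if $p_i$ does not divide $u_2$, and otherwise $v_i(w) = 0$.
A direct computation gives
$$
\begin{bmatrix} z_1 \\ z_2 \end{bmatrix}
\defeq \adj(Y_t) \, Y_s \begin{bmatrix} u_1 \\ u_2 \end{bmatrix}
\equiv (t - s) \, w \begin{bmatrix} Q^t \\ 1 \end{bmatrix} \pmod{Q^{L + q}} \, .
$$
Since $p_i$ does not divide $t - s$, we get $v_i(z_2) \le q$ and $v_i(z_1 - Q^t z_2) \ge L + q$.
\end{proof}

For each state $t$, put
$$
\Omega_t \defeq \left\{ u \in \Q \cap I_t : |u| < B \text{ and } v_i(u - Q^t) \ge L \text{ for all } i \right\} \, .
$$
Note that $v_i(u) = t$ for all $u \in \Omega_t$ and all $i$.

\begin{lmm} \label{lem:escape}
Let $\pi$ be a path from $s$ to $t$, let $u \in \Omega_t$, and let $r$ be a state other than $s$.
Then, $Y_r^{-1} Y_s f_\pi(u) \in \Omega_r$.
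\end{lmm}

\begin{proof}
Since $f_\pi(u) \in J_s$, it suffices by Lemma~\ref{lem:conj} to show that $v_i(f_\pi(u) - Q^s) \le q$ for every $i$.
Put $h \defeq v_i(\chi(d(\pi)))$, which is a multiple of $E$.
Along $\pi$, the form $\ell_i$ first decreases and then increases, either phase being possibly empty.
Hence, $v_i(\chi(\gamma)) \ge \min \{ 0, h \}$ at every point $\gamma$ where a transition is taken.
By the choice of $\alpha$ and $\alpha'$,
the last two terms in Equation~\eqref{eq:affine} have valuations greater than $q + \min \{ 0, h \}$,
and thus greater than $\min \{ s, h + t \}$.

The terms $Q^s$ and $\chi(d(\pi)) u$ have valuations $s$ and $h + t$, and these are distinct.
Indeed, they differ modulo $E$ if $s \ne t$;
if $s = t$ then $\ell_i$ is strictly monotone along $\pi$, so $h \ne 0$.
Therefore, $v_i(f_\pi(u) - Q^s) = \min \{ s, h + t \} \le q$.
\end{proof}

\begin{lmm} \label{lem:rigid}
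Let $\pi$ and $\pi'$ be paths with a common source and with targets $t$ and $t'$.
If $f_\pi(u) = f_{\pi'}(u')$ for some $u \in \Omega_t$ and $u' \in \Omega_{t'}$, then $\pi$ and $\pi'$ are equivalent.
\end{lmm}

\begin{proof}
Put $F_1 \defeq P(\pi) - P(\pi')$ and $F_2 \defeq G(\pi) - G(\pi')$.
The hypothesis reads
\begin{equation} \label{eq:four}
\chi(d(\pi)) \, u - \chi(d(\pi')) \, u' + Q^\alpha \chi(F_1) + Q^{\alpha'} \chi(F_2) = 0 \, .
\end{equation}
Let $i$ be as in Lemma~\ref{lem:separate}.
Modulo $E$, the valuations $v_i$ of the four terms are $t$, $t'$, $0$, and $q + 1$,
except that the third term vanishes if $F_1 = 0$ and the fourth vanishes if $F_2 = 0$.
If $(d(\pi), t) \ne (d(\pi'), t')$ then the first two terms have distinct valuations.
All non-zero terms then have distinct valuations, which is impossible.
Thus, $d(\pi) = d(\pi')$ and $t = t'$.

Equation~\eqref{eq:four} now shows that $u - u' \in \Z[1/Q]$.
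Besides, $v_j(u - u') \ge L$ for every $j$, so $u - u'$ is an integer multiple of $Q^L$.
Since $|u - u'| < 2B < Q^L$, we have $u = u'$.
The last two terms of Equation~\eqref{eq:four} therefore add up to zero,
and comparing their valuations modulo $E$ gives $F_1 = F_2 = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:transfer}]
For each transition $e$ from $s$ to $t$, let $M_e$ be an integer matrix that acts as $Y_s f_e Y_t^{-1}$.
By Lemmas~\ref{lem:arcs} and~\ref{lem:conj}, it maps $[0, \infty]$ into $(0, \infty)$.
Its four entries are thus non-zero and of the same sign, and we may take them to be positive.
For each word $w$ of transitions, let $M_w$ denote the corresponding product.
If $\pi$ is a path from $s$ to $t$ then $M_\pi$ acts as $Y_s f_\pi Y_t^{-1}$.

First, assume that $\pi$ and $\pi'$ are distinct equivalent paths.
Then, $M_\pi$ and $M_{\pi'}$ are proportional, so $M_{\pi \pi'} = M_{\pi' \pi}$.
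Neither path is a prefix of the other, because a path from a state to itself has a non-zero move.
Hence, the words $\pi \pi'$ and $\pi' \pi$ are distinct, and we have a non-trivial equation.

Let us turn to the converse.
Every word of transitions factors uniquely into maximal paths, which we call its \emph{blocks}.
Put $\omega \defeq Y_q(0)$.
Since $0 \in J_q$ and $v_i(0 - Q^q) = q$, Lemma~\ref{lem:conj} gives $Y_t^{-1}(\omega) \in \Omega_t$ for every $t \ne q$.
Lemma~\ref{lem:escape} and an induction on the number of blocks now show that,
if the first block $\pi$ of a word $w$ goes from $s$ to $t$, then
$$
M_w(\omega) = Y_s f_\pi(u) \quad \text{for some } u \in \Omega_t \, .
$$
In particular, $M_w(\omega) \in Y_s(J_s)$, whereas $\omega \in Y_q(J_q)$ and $s \ne q$.

Assume that $M_w(\omega) = M_{w'}(\omega)$.
By Lemma~\ref{lem:conj}.$(i)$, either both words are empty, or their first blocks have the same source.
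In the latter case, those blocks are equivalent by Lemma~\ref{lem:rigid}.
Their matrices act in the same way, so we can cancel them and repeat the argument.
Hence, $w$ and $w'$ have the same number of blocks, and corresponding blocks are equivalent.
It follows that the $M_e$ are pairwise distinct, and that they form a code if the automaton is not ambiguous.
\end{proof}

\section{Counter machines with three multipliers} \label{sec:counter}

In our construction, each multiplier will cost a generator, whereas a periodic set of integers will cost nothing.
We therefore move the whole program of a counter machine into such a set.

\subsection{Counter machines}

\begin{dfntn}[Counter machine]
A \emph{counter machine} is a finite directed graph with the following labels.
Each vertex carries a \emph{test}, that is, a condition on which of two counters $c_1$, $c_2 \in \N$ are zero.
Each edge carries an \emph{update} in $\{ (0, 0), (\pm 1, 0), (0, \pm 1) \}$, to be added to $(c_1, c_2)$.
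An edge may decrement a counter only if the test of its source requires that counter to be positive.
One vertex is named $0$, and its test requires both counters to be positive.

A \emph{run} follows edges and applies their updates, in such a way that the test of every visited vertex is satisfied.
The machine \emph{returns} if some run of positive length, starting from vertex $0$ with $c_1 = c_2 = 1$, ends at vertex $0$.
\end{dfntn}

\begin{thrm}[Minsky \cite{Minsky67}] \label{th:minsky}
It is undecidable whether a given counter machine returns.
\end{thrm}

The usual form of the theorem states that halting is undecidable for two-counter programs started with empty counters.
To obtain our form, decrement both counters before the program starts, and increment both before going back to vertex $0$ when it halts.

From now on, a counter machine $\calm$ is fixed.
Every object below is computable from $\calm$.

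\subsection{Drawing the machine on a torus}

Name the vertices of $\calm$ with the even integers $0$, $2$, $4$, \ldots{}
Give each edge six even integers $x_1$, $x_2$, $x_3$, $x_1'$, $x_2'$, $x_3'$,
greater than all vertex names, in such a way that no integer is used twice.
Put $w_j \defeq 1$ if $x_j < x_j'$ and $w_j \defeq 2$ otherwise.
Arrange the order of the integers so that
\begin{equation} \label{eq:update}
(w_1 - w_3, w_2 - w_3) \text{ is the update of the edge} \, .
\end{equation}
Each of the five updates can be obtained in this way.
Let $m$ be an even integer greater than all integers used so far.

We work in the torus $(\Z / m \Z)^3$.
A \emph{step in direction $j$} adds $1$ to the $j^\text{th}$ coordinate.
The point $(s, s, s)$ is the \emph{station} of vertex $s$.
The \emph{route} of an edge from $s$ to $s'$ starts at the station of $s$ and has nine \emph{legs},
in directions $1$, $2$, $3$, $1$, $2$, $3$, $1$, $2$, $3$.
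Each leg stops as soon as its varying coordinate reaches the corresponding value in the list
$x_1$, $x_2$, $x_3$, $x_1'$, $x_2'$, $x_3'$, $s'$, $s'$, $s'$.
The route ends at the station of $s'$, and it has exactly
\begin{equation} \label{eq:steps}
s' - s + m w_j \text{ steps in direction } j \, .
\end{equation}
Let $S$ be the set of all stations and all points of routes.
A \emph{walk} is any sequence of steps that stays in $S$.

\begin{lmm} \label{lem:torus} \leavevmode
\begin{enumerate}[$(i)$.]
\item No point of $S$ has two odd coordinates.
\item Every walk from a station to a station is a concatenation of routes.
\item There is a partition $S = S^+ \cup S^-$ with the following property.
If a walk enters a point in direction $i$ and leaves it in direction $j$,
then $j \equiv i$ or $j \equiv i + 1$ modulo $3$,
and the point is in $S^+$ iff $i = 1$ or $j = 3$.
\end{enumerate}
\end{lmm}

\begin{proof}
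The endpoints of every leg have even coordinates, whence part~$(i)$.
Moreover, a point of $S$ whose $j^\text{th}$ coordinate is odd is interior to a leg in direction $j$.
Every step in direction $j$ has such a point as one of its ends, so every step of a walk is a step of some leg.

The nine legs of an edge lie on the lines
\begin{gather*}
(*, s, s), \quad (x_1, *, s), \quad (x_1, x_2, *), \quad
(*, x_2, x_3), \quad (x_1', *, x_3), \\
(x_1', x_2', *), \quad (*, x_2', x_3'), \quad (s', *, x_3'), \quad (s', s', *) \, .
\end{gather*}
Two lines meet only if they agree in each coordinate that is fixed on both.
Hence, two distinct legs can meet only in the following ways.
\begin{itemize}
\item Consecutive legs of a route meet at their common endpoint.
\item The first legs of the edges leaving $s$ share the line $(*, s, s)$, and the second legs of those edges start on that line.
\item The ninth legs of the edges entering $s$ share the line $(s, s, *)$, and the eighth legs of those edges end on that line.
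\item The lines $(s, s, *)$ and $(*, s, s)$ meet at the station of $s$, where all ninth legs on the former end and all first legs on the latter start.
\end{itemize}
A walk that leaves the station of $s$ thus follows $(*, s, s)$ until it turns into the second leg of some edge.
It then has no choice until it completes the route of that edge.
This proves part~$(ii)$.

The list also shows that a walk can only keep its direction or increase it by $1$ modulo $3$.
A point that can be left in two directions can only be entered in direction $1$,
and a point that can be entered in two directions can only be left in direction $3$.
The condition ``$i = 1$ or $j = 3$'' therefore depends only on the point, and part~$(iii)$ follows.
\end{proof}

\subsection{Arithmetization}

Choose three distinct primes $m_1$, $m_2$, $m_3$, greater than $3$ and congruent to $1$ modulo $m$.
Let $g_j$ have multiplicative order $m$ modulo $m_j$.
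Put
$$
M \defeq m_1 m_2 m_3 \qquad \text{and} \qquad \beta \defeq 6^{3m + 1} M \, .
$$
We say that an integer $N$ has \emph{position} $(k_1, k_2, k_3) \in (\Z / m\Z)^3$ if $N \equiv g_j^{k_j} \pmod{m_j}$ for each $j$.

By the Chinese remainder theorem, there are integers $a_1$, $a_2$, $\tau > 9$ such that,
with $a_3 \defeq a_2 \tau / 18$:
\begin{itemize}
\item $a_1 \equiv 2$, $a_2 \equiv 3$, and $\tau \equiv 1$ modulo $36$;
\item $a_j \equiv g_j \pmod{m_j}$, and $a_j \equiv 1 \pmod{m_i}$ for $i \ne j$.
\end{itemize}
The three \emph{multipliers} $a_j$ are greater than $1$.
Multiplication by $a_j$ moves the position one step in direction $j$.
It changes $(\ord_2, \ord_3)$ by $(1, 0)$, $(0, 1)$, or $(-1, -1)$, according as $j = 1$, $2$, or $3$.
Fix a positive integer $N_0$ with position $(0, 0, 0)$ and $\ord_2 N_0 = \ord_3 N_0 = 4m$.

Let $D$ be the set of those multiples $N$ of $36$ that have a position in $S$ and meet the following requirement.
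If the position is a station, then the test of its vertex is satisfied
when ``$c_1 = 0$'' is read as $2^{3m+1} \nmid N$ and ``$c_2 = 0$'' is read as $3^{3m+1} \nmid N$.
Split $D$ into $D^+$ and $D^-$, according as the position is in $S^+$ or in $S^-$.
Both sets are unions of non-zero residue classes modulo $\beta$.

\begin{dfntn}
A sequence $(j_1, \dotsc, j_n)$ over $\{ 1, 2, 3 \}$, with $n \ge 1$, is \emph{admissible}
if all the numbers $N_i \defeq a_{j_i} N_{i-1}$, $i \in \seg{1}{n}$, belong to $D$.
\end{dfntn}

\begin{lmm} \label{lem:mult} \leavevmode
\begin{enumerate}[$(i)$.]
\item If an admissible sequence satisfies $N_n \equiv N_0$ or $a_3 N_n \equiv a_2 N_0$ modulo $M$, then $\calm$ returns.
\item If $\calm$ returns, then some admissible sequence satisfies $j_1 = 1$, $N_n \equiv N_0 \pmod{\beta}$,
and the following for each $i \in \seg{1}{n}$, where $j_{n+1} \defeq 1$:
$j_{i+1} \equiv j_i$ or $j_{i+1} \equiv j_i + 1$ modulo $3$, and $N_i \in D^+$ iff $j_i = 1$ or $j_{i+1} = 3$.
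\end{enumerate}
\end{lmm}

\begin{proof}
Start from $N_0$, follow a concatenation of routes, and multiply by $a_j$ at each step in direction $j$.
By \eqref{eq:update} and~\eqref{eq:steps}, the number $N$ obtained at each station satisfies
$$
\ord_2 N = m(c_1 + 3) \qquad \text{and} \qquad \ord_3 N = m(c_2 + 3) \, ,
$$
where $(c_1, c_2)$ is $(1, 1)$ plus the sum of the updates so far.
As long as $c_1$, $c_2 \ge 0$, the definition of $D$ thus reads the tests correctly.

$(i)$.
The second congruence would put $N_n$ at position $(0, 1, -1)$, against Lemma~\ref{lem:torus}.$(i)$.
Hence, the positions of $N_0$, \ldots, $N_n$ form a closed walk at the station of vertex $0$.
By Lemma~\ref{lem:torus}.$(ii)$, this walk is a concatenation of routes.
By induction, the counters stay non-negative and all tests are satisfied, so the corresponding edges form a run.

$(ii)$.
Concatenate the routes of a returning run.
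Each route has at most $3m - 2$ steps in direction $3$, so both valuations remain at least $2$.
All the $N_i$ are therefore multiples of $36$, and the sequence is admissible.
Both counters are positive at the end, so $6^{4m}$ divides $N_n$.
Since $N_n$ and $N_0$ have the same position, they are congruent modulo $\beta$.
The last assertion is Lemma~\ref{lem:torus}.$(iii)$, applied to the walk extended with a second copy of its first step.
\end{proof}

\section{Two-by-two matrices} \label{sec:two-two}

We now build a marking automaton $\cala$ that is ambiguous iff $\calm$ returns.
Informally, one path zigzags between the two coordinate axes, and each round trip multiplies its abscissa by some $a_j$.
It leaves a mark wherever it turns.
The marks on the vertical axis are compensated by loops at state $1$.
Those on the horizontal axis are matched by a second path, which runs along that axis and can match marks only at points of $D$.

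\subsection{The automaton}

Define $\theta \colon \Z \to \{ 0, 1 \}$ by setting, for each even $x$,
$$
(\theta(x), \theta(x + 1)) \defeq
\begin{cases}
(0, 0) & \text{if } x \in D^+, \\
(1, 1) & \text{if } x \in D^-, \\
(1, 0) & \text{if } x \equiv 0 \pmod{\beta}, \\
(0, 1) & \text{otherwise.}
\end{cases}
$$
The function $\theta$ has period $\beta$.
Because of the third case, each of its even periods is a multiple of $\beta$.
Put $x_0 \defeq N_0 + 2$, $\delta \defeq (-x_0, N_0)$,
\begin{gather*}
\Theta \defeq 1 - \ttx^\beta \,, \qquad
\Phi \defeq 1 + \ttx \,, \qquad
V \defeq \sum_{i = 0}^{\beta - 1} \theta(x_0 + i) \, \ttx^i \,, \\
d_0 \defeq (2a_1, -2) \,, \quad
d_1 \defeq (-2, 2) \,, \quad
d_2 \defeq (2a_2, -2) \,, \quad
d_3 \defeq (-18, \tau) \, .
\end{gather*}
The automaton $\cala$ has three states and the following ten transitions.
$$
\begin{array}{|l|c|c|c|c|}
\hline
\text{Transition} & \text{Source} & \text{Target} & \text{Move} & \text{Stamp} \\
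\hline
\ttc_i, \ i \in \{ 0, 1 \} & 1 & 1 & (0, -1) & i \, \Theta \Phi \\
\tth & 1 & 2 & (x_0, 0) & 0 \\
\ttb_i, \ i \in \{ 0, 1 \} & 2 & 2 & (1, 0) & i \, \Theta \\
\tto & 2 & 3 & \delta + d_0 & V - \Theta \Phi \, [\delta] \\
\ttr_i, \ i \in \{ 0, 1, 2, 3 \} & 3 & 3 & d_i & i \, \Theta \Phi \, (1 - [d_i]) \\
\hline
\end{array}
$$
The form $\lambda$ is positive on $\delta$ and on each $d_i$, so $\cala$ is a marking automaton.
Its transitions are pairwise inequivalent.
Note that $d_i$ points down and to the right if $i$ is even, and up and to the left if $i$ is odd.
Note also that each $d_i$ has an even abscissa.

\subsection{The equation of two paths}

Two distinct equivalent paths remain so when we add $\tth$ or $\tth\tto$ in front of both, or $\tto$ or $\tth\tto$ after both.
Hence, we only need to consider paths from state $1$ to state $3$.
Such a path has the form
$$
\pi = u \, \tth \, w \, \tto \, z
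\quad \text{with} \quad
u \in \{ \ttc_0, \ttc_1 \}^\star, \
w \in \{ \ttb_0, \ttb_1 \}^\star, \
z \in \{ \ttr_0, \ttr_1, \ttr_2, \ttr_3 \}^\star \, .
$$
We translate it so that its pivot is the origin.
Then, $u$ descends the vertical axis, and $\tto$ is taken at $O \defeq (x_0 + |w|, 0)$.
Let $W$ be the sum of the $[\gamma]$ over the points $\gamma$ at which $\ttc_1$ is taken;
these points have the form $(0, y)$ with $y \ge 1$.
Define $U$ in the same way for $\ttb_1$;
the points involved have the form $(x, 0)$ with $x_0 \le x < x_0 + |w|$.

Write $\ttr_0 z = \ttr_{i_1} \dotsm \ttr_{i_k}$.
The \emph{zigzag} of $\pi$ is the sequence of points
$$
\zeta_0 \defeq T \defeq O + \delta = (|w|, N_0) \,, \qquad \zeta_l \defeq \zeta_{l-1} + d_{i_l} \quad (1 \le l \le k) \, .
$$
We call $i_l$ the \emph{index} of its $l^\text{th}$ step.
The transition $\tto$ ends at $\zeta_1$, and $\pi$ ends at $\zeta_k$.
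The form $\lambda$ increases strictly along the zigzag, and $\lambda(T) > \lambda(O)$.
With the conventions $i_0 \defeq 1$ and $i_{k+1} \defeq 0$, put
$$
K \defeq \sum_{l = 0}^k (i_{l+1} - i_l) \, [\zeta_l] \, .
$$
Thus, $K$ has coefficient $-1$ at $T$, and it records the changes of index.
The stamps of the $\ttr_i$ telescope, so the stamps of the translated path add up to
$$
\Theta \Phi (W + K) + \Theta U + V [O] \, .
$$

Let $\pi'$ be a second such path, with primed notation.
Let $F$ be the part of $K - K'$ that is supported on the horizontal axis.
The polynomials $\Theta$, $\Phi$, $V$, $U$, and $U'$ do not involve $\tty$, so we can separate the powers of $\tty$.
We find that $\pi$ and $\pi'$ are equivalent iff $|u| = |u'|$, their zigzags end at the same point, and
\begin{align}
K - K' - F & = W' - W \, , \label{eq:off} \\
\Theta (\Phi F + U - U') & = V ([O'] - [O]) \, . \label{eq:on}
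\end{align}
Equation~\eqref{eq:off} implies that, off the horizontal axis,
$K - K'$ is supported on the vertical axis and has coefficients in $\{ -1, 0, 1 \}$.
If $w$ is empty and $\Delta \defeq |w'|$ is a multiple of $\beta$, then Equation~\eqref{eq:on} becomes
\begin{equation} \label{eq:table}
U' = \Phi F + \sum_{x_0 \le x < x_0 + \Delta} \theta(x) \, \ttx^x \, .
\end{equation}

\subsection{From runs to ambiguity}

\begin{prpstn} \label{prop:complete}
If $\calm$ returns then $\cala$ is ambiguous.
\end{prpstn}

\begin{proof}
Take a sequence $(j_1, \dotsc, j_n)$ as in Lemma~\ref{lem:mult}.$(ii)$, and put $\Delta \defeq N_n - N_0$.
This is a positive multiple of $\beta$.

Let $N$ be a positive multiple of $36$.
A \emph{trip of type $j$} starts at $(N, 0)$, reaches the vertical axis with steps of one odd index,
and comes back to the horizontal axis with steps of one even index.
The two indices are $(1, 0)$, $(1, 2)$, or $(3, 2)$, according as $j = 1$, $2$, or $3$.
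The trip meets the vertical axis at the even height $N$ or $\tau N / 18$, and it ends at $(a_j N, 0)$.

Let $w$ be empty, so that $T = (0, N_0)$.
Choose $z$ so that the zigzag of $\pi$ proceeds as follows.
It goes from $T$ to $(N_1, 0)$ with index $0$; this is the second half of a trip of type $j_1 = 1$ from $(N_0, 0)$.
It then makes trips of types $j_2$, \ldots, $j_n$, which lead to $(N_n, 0)$.
Finally, it takes $N_0 / 2$ steps of index $1$, which lead to $(\Delta, N_0)$, and one step of index $0$.

Let $z'$ be empty and let $w'$ have length $\Delta$.
Then, $T' = (\Delta, N_0)$, $K' = -[T']$, and the two zigzags end at the same point.
Since $K$ also has coefficient $-1$ at $T'$, the polynomial $K - K'$ is supported on the two axes.
On the vertical axis, its non-zero coefficients equal $\pm 1$ and lie at positive heights.
We can thus choose $u$ and $u'$ of equal length so that Equation~\eqref{eq:off} holds.

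At $(N_i, 0)$, the incoming index is $0$ if $j_i = 1$ and $2$ otherwise,
while the outgoing index is $3$ if $j_{i+1} = 3$ and $1$ otherwise.
The case $(j_i, j_{i+1}) = (1, 3)$ does not occur.
By Lemma~\ref{lem:mult}.$(ii)$, the coefficient of $F$ at $(N_i, 0)$ is therefore $+1$ if $N_i \in D^+$ and $-1$ if $N_i \in D^-$.
The $N_i$ are distinct and even, and $x_0 \le N_i \le x_0 + \Delta - 2$ for $i \in \seg{1}{n}$.
By the definition of $\theta$, the right-hand side of Equation~\eqref{eq:table} has coefficients in $\{ 0, 1 \}$
and exponents in $\seg{x_0}{x_0 + \Delta - 1}$.
Choosing the letters of $w'$ accordingly makes the distinct paths $\pi$ and $\pi'$ equivalent.
\end{proof}

\subsection{From ambiguity to runs}

In the next two lemmas, $\pi$ and $\pi'$ are equivalent paths from state $1$ to state $3$.

\begin{lmm} \label{lem:same}
If $|w| = |w'|$ then $\pi = \pi'$.
\end{lmm}

\begin{proof}
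We have $O = O'$, so Equation~\eqref{eq:on} gives $\Phi F = U' - U$.
The right-hand side is supported to the left of $O$.
The left-hand side is supported to the right of $O$, because $\lambda$ exceeds $\lambda(O)$ on both zigzags.
Hence, $F = 0$ and $U = U'$, and thus $w = w'$.

Assume that $z \ne z'$.
The zigzags have the same start and the same end, so neither is a proper prefix of the other.
They therefore separate at some point $\zeta$, with outgoing indices $i \ne i'$.
The coefficient of $K - K'$ at $\zeta$ is $i - i'$.
By Equation~\eqref{eq:off}, $\zeta$ lies on the vertical axis and $|i - i'| = 1$.
One zigzag thus leaves that axis to the left, and the other leaves it to the right.

Let $\zeta'$ be their next common point.
Between $\zeta$ and $\zeta'$, a change of index in one zigzag cannot be cancelled by the other,
so it can only occur on the vertical axis.
But both zigzags move away from that axis, so neither changes index before $\zeta'$.
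The abscissa of $\zeta'$ is then both negative and positive, which is absurd.

Hence, $z = z'$ and $K = K'$.
Equation~\eqref{eq:off} now gives $W = W'$, and thus $u = u'$.
\end{proof}

\begin{lmm} \label{lem:different}
If $|w| < |w'|$ then $\calm$ returns.
\end{lmm}

\begin{proof}
Since $\lambda(T) < \lambda(T')$, the point $T$ is not on the zigzag of $\pi'$.
The coefficient of $K - K'$ at $T$ is thus $-1$.
As $T$ has height $N_0 \ne 0$, it lies on the vertical axis by Equation~\eqref{eq:off}.
Hence, $w$ is empty, $T = (0, N_0)$, and $T' = (\Delta, N_0)$ with $\Delta \defeq |w'| > 0$.

The point $T'$ is on neither axis, and $K'$ has coefficient $-1$ there.
By Equation~\eqref{eq:off}, $T'$ lies on the zigzag of $\pi$.
In particular, $\Delta$ is even, and all points of both zigzags have even abscissas.
Reducing Equation~\eqref{eq:on} modulo $\Theta$ shows that $\Delta$ is a period of $\theta$.
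Therefore, $\beta$ divides $\Delta$ and Equation~\eqref{eq:table} holds.

Assume that $F$ has a non-zero coefficient $\epsilon$ at $(x, 0)$.
Then, $x$ is even, and $\Phi F$ has coefficient $\epsilon$ at both $(x, 0)$ and $(x + 1, 0)$.
The coefficients of $U'$ are in $\{ 0, 1 \}$ and its exponents are in $\seg{x_0}{x_0 + \Delta - 1}$.
Equation~\eqref{eq:table} thus forces $x$ and $x + 1$ to lie in that interval, $\epsilon = \pm 1$, and $\theta(x) = \theta(x + 1)$.
The last equality means that $x \in D$.

Now follow the zigzag of $\pi$ from $T$ to $T'$.
Call a point strictly between them a \emph{corner} if the index changes there.
No corner is on the zigzag of $\pi'$, because $\lambda$ is less than $\lambda(T')$ at each corner.
By Equation~\eqref{eq:off} and the previous paragraph, the index changes by $\pm 1$ at each corner,
and each corner lies on the vertical axis or has the form $(x, 0)$ with $x \in D$.

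A straight stretch never returns to the axis that it leaves.
The corners therefore alternate between the two axes, starting with the horizontal one.
There is at least one corner, because the first stretch descends while $T$ and $T'$ have the same height.
Let $(N_1, 0)$, \ldots, $(N_n, 0)$ be the corners on the horizontal axis, in order.
We have $N_1 = a_1 N_0$.
Between two consecutive ones, the indices are $(1, 0)$, $(1, 2)$, or $(3, 2)$,
so the abscissa is multiplied by $a_1$, $a_2$, or $a_3$.
Thus, $N_1$, \ldots, $N_n$ come from an admissible sequence.

The zigzag leaves $(N_n, 0)$ with index $1$ or $3$, hence with slope $-r$ for some $r \in \{ 1, a_3 / a_2 \}$.
Either $T'$ lies on that stretch, and then $N_0 = r (N_n - \Delta)$.
Or $T'$ lies on the next stretch, which starts at $(0, r N_n)$, and then $\Delta = a (r N_n - N_0)$ for some $a \in \{ a_1, a_2 \}$.
Since $M$ divides $\Delta$ and the multipliers are invertible modulo $M$, both cases give $r N_n \equiv N_0 \pmod{M}$.
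Lemma~\ref{lem:mult}.$(i)$ concludes the proof.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{prop:complete} and Lemmas~\ref{lem:same} and~\ref{lem:different}, $\cala$ is ambiguous iff $\calm$ returns.
Add $k - 10$ new states to $\cala$, each with a single loop whose move is $(1, 0)$ and whose stamp is $0$.
Distinct powers of such a loop have distinct moves, so ambiguity is unaffected.
Theorem~\ref{th:transfer} then yields $k$ distinct non-singular matrices with positive integer entries,
computable from $\calm$, that form a code iff $\calm$ does not return.
Theorem~\ref{th:minsky} completes the proof.
\end{proof}

In particular, \pbfree{\carre{\Z}{2}}, \pbfree{\carre{\Q}{2}}, and \pbfree{\mathrm{GL}(2, \Q)} are undecidable.
Two natural strengthenings of Theorem~\ref{th:main} are beyond our proof.

\begin{open}[see \cite{CHK99,BCK04,CN12} for $k = 2$]
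For which $k \in \seg{2}{9}$ is \pbkfree{k}{\carre{\N}{2}} decidable?
\end{open}

\begin{open}[see \cite{CHK99,CN12}]
Is freeness decidable for upper-triangular matrices in $\carre{\N}{2}$?
\end{open}

Concerning the second question, our maps $f_e$ are affine,
but the changes of coordinates in Section~\ref{sec:ping-pong} destroy their common fixed point.

\section{Matrices of higher dimension} \label{sec:higher}

Generators can be traded for dimension by means of the following result.

\begin{thrm}[Cassaigne and Nicolas {\cite[Section~8]{CN12}}] \label{th:trade}
For any semiring $\mathbb{K}$ whose underlying set is recursive and any integers $k$, $d \ge 1$,
the decidability of \pbkfree{k + 1}{\carre{\mathbb{K}}{d}} implies that of \pbkfree{kd + 1}{\mathbb{K}}.
\end{thrm}

\begin{crllr} \label{cor:dim}
Let $(k_0, d_0)$ be one of the pairs $(10, 2)$, $(6, 4)$, $(4, 6)$, $(3, 10)$, and $(2, 18)$.
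For all integers $k \ge k_0$ and $d \ge d_0$, \pbkfree{k}{\carre{\N}{d}} is undecidable.
\end{crllr}

\begin{proof}
For each listed pair and each $k \ge k_0$, we have $(k - 1) d_0 / 2 + 1 \ge 10$.
Apply Theorem~\ref{th:trade} to $\mathbb{K} \defeq \carre{\N}{2}$,
and view the matrices of dimension $d_0 / 2$ over $\mathbb{K}$ as matrices of dimension $d_0$ over $\N$.
Theorem~\ref{th:main} then settles the case $d = d_0$.
Padding with an identity block settles the case $d > d_0$.
\end{proof}

Table~\ref{tab:dim} compares these bounds with those of \cite{CN12}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|cccccccc|}
\hline
Number $k$ of generators & $2$ & $3$ & $4$ & $5$ & $6$ & $7$--$9$ & $10$--$12$ & $\ge 13$ \\
\hline
Dimension in \cite{CN12} & $36$ & $18$ & $12$ & $9$ & $9$ & $6$ & $6$ & $3$ \\
Dimension in Corollary~\ref{cor:dim} & $18$ & $10$ & $6$ & $6$ & $4$ & $4$ & $2$ & $2$ \\
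\hline
\end{tabular}
\caption{\label{tab:dim}Least dimension $d$ for which \pbkfree{k}{\carre{\N}{d}} is proven undecidable.}
\end{table}

\end{document}
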